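\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title[Smooth and unitary multiplicities in branching]{Smooth and unitary multiplicities in branching to reductive subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lie groups, unitary representations, branching rules, symmetry breaking operators, Plancherel measure, complementary series}
\subjclass{22E46, 22E45, 22E30, 43A85}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\HH}{\mathscr{H}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
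\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We study the restriction of an irreducible unitary representation $\pi$ of a real reductive group to an arbitrary reductive subgroup $H$. We prove that, for Plancherel almost every representation $\sigma$ of $H$, the multiplicity of $\sigma$ in the direct integral decomposition equals $\dim\Hom_H(\pi^\infty,\sigma^\infty)$. No decay of the matrix coefficients of $\pi$ is assumed, and the multiplicities may be infinite. In particular, a discrete series representation of $H$ is a direct summand of $\pi$ as soon as it is a quotient of the smooth vectors. We also show that every tempered quotient of the smooth vectors is weakly contained in the restriction. These results come from an a priori estimate which holds in every unitary representation of a Lie group containing $H$ as a reductive subgroup. When $H$ has real rank one, we show that the rest of the decomposition is discrete and we determine all its non-tempered summands.
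\end{abstract}

\maketitle

\section*{Introduction}
An irreducible unitary representation $\pi$ of a reductive Lie group $G$ breaks up, under a reductive subgroup $H$, into a direct integral of irreducible representations. To find the \emph{branching rule} is to find the measure and the multiplicities in this integral. When there is continuous spectrum this is a problem in spectral theory, and it has mostly been solved one family at a time.

Sepp\"anen \cite{sep} decomposed the scalar holomorphic representations of $SO(2,n)$ under $SO_0(1,n)$ by means of hypergeometric orthogonal polynomials. For small parameters the restriction is not tempered, and a complementary series representation appears beside the continuous spectrum. He pointed out that a general theory for such singular parameters is missing. Neretin \cite{ner} treated the scalar holomorphic representations of the classical groups, and M\"ollers and Oshima \cite{mo} the most degenerate representations of $O(1,N)$. Discrete components for groups of rank one were constructed in \cite{spv} and \cite{moz}, among other places. All these works rest on explicit formulas.

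There is a second notion of multiplicity, which involves no spectral theory. It is the dimension of the space $\Hom_H(\pi^\infty,\sigma^\infty)$ of intertwining operators between smooth vectors, called \emph{symmetry breaking operators} in Kobayashi's programme \cite{kob}. Frahm \cite{frahm} showed that it bounds the unitary multiplicity from above, and observed that not every symmetry breaking operator contributes to the unitary decomposition. The question is which ones do. The two multiplicities agree if the restriction is discrete with finite multiplicities (cf \cite{kob2}). They can also be compared for certain spherical pairs over which the matrix coefficients are integrable; see Sakellaridis and Venkatesh \cite[Ch.~6]{sv} and C.~Zhang \cite{czhang} for $p$-adic groups, and Beuzart-Plessis \cite{bp} for tempered representations of real unitary groups. For singular $\pi$ the integrals used there diverge in general.

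We answer the question for almost every tempered $\sigma$, for all $G$, $H$ and $\pi$. Let $d\sigma$ be the Plancherel measure of $H$. We prove (Theorem~\ref{main}) that
\begin{equation}\label{rule}
\pi|_H\;\cong\;\int_{\widehat H}^{\oplus}\dim\Hom_H(\pi^\infty,\sigma^\infty)\cdot\sigma\,d\sigma\;\oplus\;\pi_s,
\end{equation}
where $\pi_s$ is carried by a set of Plancherel measure zero. Thus a discrete series representation of $H$ which is a quotient of $\pi^\infty$ is a direct summand of $\pi$, with the same multiplicity. Moreover \emph{every} tempered quotient of $\pi^\infty$ lies in the support of $\pi|_H$ (Theorem~\ref{weak}). The method does not require $G$ to be reductive, so it also applies to the oscillator representation and to $L^2(H/H_0)$ for reductive $H_0$.

If $H$ has real rank one, as in \cite{sep}, we show that $\pi_s$ is a discrete sum and we express its non-tempered multiplicities in terms of a Jacquet module of $\pi$ (Theorem~\ref{rankone}). This gives the whole branching rule unless $\pi$ has an exponent exactly on the unitary axis. We do not determine $\pi_s$ in higher rank.

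The main step is an estimate (Theorem~\ref{estimate}) showing that a distribution vector with square integrable $H$-orbit is the image of a vector in the Hilbert space under an $H$-invariant differential operator. It is proved by localising the resolvent of such an operator over the symmetric space of $H$. The localisation uses the convexity of Kempf and Ness \cite{kn}. It was suggested by the Euler--Poincar\'e idempotents of Meyer and Solleveld \cite{ms} for $p$-adic groups. We quantise symbols through the exponential map, as Nelson and Venkatesh do in \cite{nv}.

Section 1 fixes the setting. In Section 2 we construct a partition of unity, and in Section 3 we study a family of invariant differential operators. The two are combined in Section 4. Section 5 contains the branching theorems, and Section 6 deals with subgroups of rank one.

\section{Reductive subgroups and their multiplicities}
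Let $H$ be a finite covering of an open subgroup of $\mathbf H(\mathbb R)$, where $\mathbf H$ is a reductive algebraic group over $\mathbb R$. A finite-dimensional representation of $H$ is called \emph{rational} if it comes from an algebraic representation of $\mathbf H$. Let $G$ be any Lie group containing $H$ such that its Lie algebra $\g$ is a rational $H$-module. We then call $H$ a \emph{reductive subgroup} of $G$. This covers all connected semisimple subgroups with finite centre.

Let $L\subset H$ be a maximal compact subgroup and $\mathfrak h=\mathfrak l\oplus\mathfrak q$ the Cartan decomposition. We put $\XX=H/L$ and $o=eL$. Each rational representation is given an inner product for which $L$ acts orthogonally and $\mathfrak q$ acts symmetrically.

Fix a rational representation $r=r_1\oplus r_1^*$, where $r_1$ contains $\g$ and is faithful on $\mathfrak h$, and let $\|h\|$ be the operator norm of $r(h)$. Then $\|h\|=\|h^{-1}\|$ bounds the norm of $h$ on $\g$ and on $\g^*$, and $\|h\|^{-N}$ is integrable for large $N$. We scale the invariant Riemannian metric on $\XX$ so that
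\begin{equation}\label{dist}
d(o,ho)\le\log\|h\|.
\end{equation}

Let $(\pi,\HH)$ be a unitary representation of $G$ on a separable Hilbert space, with smooth vectors $\HH^\infty$. Let $\UU_k(\g)$ be the usual filtration of the complex enveloping algebra, and put $\|v\|_k^2=\sum_b\|\pi(b)v\|^2$, where $b$ runs through a basis of $\UU_k(\g)$. The completion of $\HH^\infty$ in this norm is $\HH^k$, and its antidual is $\HH^{-k}$. The smooth vectors are dense in $\HH^{\pm k}$, and $\pi(h)$ has norm at most $C\|h\|^k$ on these spaces.

We write $\HH=\HH_{ac}\oplus\HH_s$ for the decomposition of $\pi|_H$ into the parts which are absolutely continuous and singular with respect to $d\sigma$. Thus $\HH_{ac}$ is the largest subrepresentation which embeds in a multiple of $L^2(H)$.

\begin{defin}
The \emph{unitary multiplicity} $\mult_2(\pi,\sigma)$ is defined, for almost every $\sigma$, by
$$\HH_{ac}\cong\int^\oplus_{\widehat H}\mult_2(\pi,\sigma)\cdot\sigma\,d\sigma .$$
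The \emph{smooth multiplicity} $\mult_\infty(\pi,\sigma)$ is the dimension of the space of continuous $H$-intertwining operators $\HH^\infty\to\HH_\sigma$. Both take values in $\{0,1,\dots,\infty\}$.
\end{defin}

Such an operator automatically maps $\HH^\infty$ continuously into $\HH_\sigma^\infty$. Hence $\mult_\infty$ is the dimension appearing in \eqref{rule}.

\section{The null cone and a partition of unity}
Let $W=\operatorname{End}(r^{\otimes4})\oplus\mathbb R$, where $H$ acts by left multiplication on the first summand and trivially on the second. We fix a number $R\ge1$, to be chosen later, and put
$$\eta_t=(t\operatorname{Id},R),\qquad \Omega=\{h\eta_t\mid h\in H,\ t>0\}.$$
The vector $\eta_0$ is $H$-invariant. With the Hilbert--Schmidt norm on the first summand we have
\begin{equation}\label{proper}
|h^{-1}\eta_t|\ge\max(1,\,t\|h\|^4).
\end{equation}

Put $U=\g^*\oplus W$. The \emph{null cone} $\mathscr N\subset U$ is the common zero set of the homogeneous $H$-invariant polynomials of positive degree. For $u\in U\setminus\{0\}$ we define
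$$E_u(hL)=\log|h^{-1}u|,\qquad \Phi(u)=dE_u(o).$$
Along a geodesic, $E_u$ has the form $\frac12\log\sum c_ie^{\lambda_is}$ with $c_i\ge0$. Hence it is convex. If $\Phi(u)=0$, then the complex orbit of $u$ is closed by the Kempf--Ness theorem \cite{kn}, so an invariant polynomial separates $u$ from $0$. Therefore
\begin{equation}\label{KN}
\Phi(u)\ne0\quad\text{for } u\in\mathscr N\setminus\{0\}.
\end{equation}

\begin{prop}\label{beta}
There is a smooth function $\beta$ on $U\setminus\{0\}$, homogeneous of degree zero, whose support is disjoint from $\mathscr N$ and contained in $\{|\Phi|\le1\}$, such that
$$\int_H\beta(h^{-1}u)\,dh=1\qquad\text{for all }u\in\g^*\times\Omega.$$
\end{prop}

\begin{proof}
By \eqref{KN} and homogeneity there is an $\varepsilon\in(0,1]$ such that $|\Phi|>\varepsilon$ on $\mathscr N\setminus\{0\}$. Let $\Theta$ be the Mathai--Quillen Thom form \cite{mq} of $T^*\XX$ for the Levi-Civita connection, in the version supported in the discs of radius $\varepsilon$. It is closed, has integral one over each fibre, and is natural under isometries.

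The pull-back of $\Theta$ by the section $dE_u$ is a density on $\XX$. Since $E_{hu}(hx)=E_u(x)$, it has the form $\beta(h^{-1}u)\,dh$. The number $\beta(u)$ depends smoothly on the $1$-jet of $dE_u$ at $o$, and it vanishes if $|\Phi(u)|>\varepsilon$. This gives everything except the value of the integral.

To compute it we may take $u=(\xi,\eta_t)$ with $t>0$. By \eqref{dist} and \eqref{proper}, $E_u(x)\ge4d(o,x)+\log t$. By convexity, the radial derivative of $E_u$ is then at least $3$ outside a large ball. The same holds for every convex combination of $E_u$ and $\frac12d(o,\cdot)^2$. The corresponding pull-backs of $\Theta$ thus vanish outside the ball, and by Stokes' theorem they have the same integral. The differential of $\frac12d(o,\cdot)^2$ has a single zero, of index one, so this integral is one.
\end{proof}

\section{A family of invariant differential operators}
Consider the direct product $\Gamma=G\times W^*$, whose Lie algebra is $U^*$. For $\eta\in W$ it has the unitary representation
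$$\pi_\eta(g,y)=e^{iy(\eta)}\pi(g).$$
Let $\UU=\bigcup\UU_k$ be the complex enveloping algebra of $U^*$, with its natural $H$-action. An element $a\in\UU$ is a polynomial map $\eta\mapsto a(\eta)$ with values in $\UU(\g)$, and we also write $a(\eta)$ for the operator $\pi_\eta(a)$. The Sobolev norms of $\pi_\eta$ are denoted by $\|\cdot\|_{k,\eta}$. They satisfy
\begin{equation}\label{gain}
\|v\|_k\le C|\eta|^{-N}\|v\|_{k+N,\eta},\qquad
\|f\|_{-k-N,\eta}\le C|\eta|^{-N}\|f\|_{-k}.
\end{equation}

Let $\mathscr A_k=\UU_k^H$. The graded algebra of $\mathscr A=\bigcup\mathscr A_k$ is $\mathbb C[U]^H$. By Hilbert's theorem it has finitely many homogeneous generators $p_i$, of degrees $d_i$. From now on $m$ denotes a positive common multiple of the $d_i$. We define
$$\Delta=\sum_a a^*a\in\mathscr A_{2m},$$
where $a$ runs through a basis of $\mathscr A_m$ containing $1$. The principal symbol of $\Delta$ is positive outside $\mathscr N$, because the $p_i^{m/d_i}$ are symbols of elements of $\mathscr A_m$. Moreover
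\begin{equation}\label{equiv}
\Delta(\eta)\ge1,\qquad \pi(h)\Delta(\eta)\pi(h)^{-1}=\Delta(h\eta).
\end{equation}

In general $\Delta(\eta)$ is not elliptic. The next two lemmas show that it nevertheless has an inverse which loses only a bounded number of derivatives, uniformly in $\eta$.

\begin{lemma}\label{apriori}
Given $k$ and $m$, there are $n$, $R_0$ and $C$, independent of $\pi$, such that
$$\|v\|_{k,\eta}\le C\|\Delta(\eta)v\|_{n,\eta}$$
for all $v\in\HH^\infty$ and all $\eta\in W$ with last coordinate $R\ge R_0$.
\end{lemma}

\begin{proof}
Let $F$ be the $H$-module dual to $\UU_k$, with any inner product, and consider the covariants $\mathscr M_j=(\UU_j\otimes F)^H$. Their union is an $\mathscr A$-bimodule. Its graded module $(\mathbb C[U]\otimes F)^H$ is finitely generated over $\mathbb C[U]^H$, again by Hilbert's theorem.

A monomial of large degree in the $p_i$ is divisible by some $p_i^{m/d_i}$. Hence there is an $n\ge k$ such that $\mathscr M_j=\mathscr A_m\mathscr M_{j-m}+\mathscr M_{j-1}$ for all $j>n$, where products denote linear spans. By induction,
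\begin{equation}\label{gen}
\mathscr M_{j+m}=\mathscr A_m\mathscr M_j\qquad(j\ge n).
\end{equation}

We suppress $\eta$ from the notation. An element $b\in\mathscr M_j$ maps $\HH^\infty$ to $\HH^\infty\otimes F$. Put $|v|_j^2=\sum_b\|bv\|^2$, summed over a basis of $\mathscr M_j$. All constants below come from linear relations in $\UU\otimes F$, so they do not depend on $\pi$ or $\eta$. The last coordinate of $\eta$ is an element of $\mathscr A_1$, and therefore
\begin{equation}\label{R}
R|v|_{j-1}\le C|v|_j.
\end{equation}

Let $a$ and $b$ run through the bases of $\mathscr A_m$ and $\mathscr M_n$. By \eqref{gen},
$$c|v|_{n+m}^2\le\sum_{a,b}\|abv\|^2
=\sum_b\langle b\Delta v,bv\rangle+\sum_b\langle[\Delta,b]v,bv\rangle$$
for some $c>0$. The commutator $[\Delta,b]$ lies in $\mathscr M_{n+2m-1}$. By \eqref{gen} it is a sum of terms $a'b'$ with $a'\in\mathscr A_m$ and $b'\in\mathscr M_{n+m-1}$. For such a term, \eqref{R} gives
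$$|\langle a'b'v,bv\rangle|=|\langle b'v,(a')^*bv\rangle|\le C|v|_{n+m-1}|v|_{n+m}\le CR^{-1}|v|_{n+m}^2.$$
If $R$ is large, these terms can be absorbed on the left. We obtain
$$|v|_{n+m}\le C|\Delta v|_n\le C\|\Delta v\|_{n,\eta}.$$
Finally, the identity map of $\UU_k$ is an element of $\mathscr M_k$, so $\|v\|_{k,\eta}\le C|v|_{n+m}$.
\end{proof}

\begin{lemma}\label{bij}
For $\eta\in\Omega$, the operator $\Delta(\eta)$ is a bijection of $\HH^\infty$.
\end{lemma}

\begin{proof}
By \eqref{equiv} we may take $\eta=\eta_t$ with $t>0$. In this proof the constants may depend on $\eta$. We first show that $\Delta(\eta)$, as a left invariant operator on $G$, is hypoelliptic. By symmetrisation,
$$(\Delta(\eta)\phi)(g)=p(-i\partial_X,\eta)\,\phi(g\exp X)|_{X=0},$$
where $p$ is an $H$-invariant polynomial on $U$ whose top part is the principal symbol of $\Delta$.

Given $\xi\in\g^*$, choose $h$ minimising $\lambda=|h^{-1}(\xi,\eta)|$. This is possible by \eqref{proper}, which also gives $\|h\|\le C\lambda^{1/4}$ and $|\xi|\le C\lambda^{5/4}$. The function $\Phi$ vanishes at $h^{-1}(\xi,\eta)$. So \eqref{KN} and the invariance of $p$ give $|p(\xi,\eta)|\ge c\lambda^{2m}$ for large $\xi$, and
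\begin{equation}\label{hypo}
|\partial_\xi^\alpha p(\xi,\eta)|\le C\|h\|^{|\alpha|}\lambda^{2m-|\alpha|}\le C|p(\xi,\eta)|\,|\xi|^{-3|\alpha|/5}.
\end{equation}

In local coordinates on $G$, write $x\exp X=x+J(x)X+O(|X|^2)$, with $J(x)$ invertible. By Leibniz' rule the full symbol of $\Delta(\eta)$ is
$$q(x,\xi)=\sum_\alpha(\partial_\xi^\alpha p)(J(x)^t\xi,\eta)\,c_\alpha(x,\xi),$$
where $c_0=1$ and $c_\alpha$ is a polynomial in $\xi$ of degree at most $|\alpha|/2$. By \eqref{hypo} the term $\alpha=0$ dominates. For large $\xi$, locally uniformly in $x$, we get
$$|q|\ge c,\qquad |\partial_\xi^\alpha\partial_x^\gamma q|\le C|q|\,|\xi|^{-3|\alpha|/5+2|\gamma|/5}.$$
Since $2/5<3/5$, these are H\"ormander's sufficient conditions for hypoellipticity \cite[\S22.1]{hor}.

Now let $f\in\HH^\infty$. The Friedrichs extension of $\Delta(\eta)\ge1$ provides $v\in\HH$ with $\Delta(\eta)v=f$ in the weak sense. For each $w\in\HH$, the operator $\Delta(\eta)$ maps the function $\langle\pi(g)v,w\rangle$ to the smooth function $\langle\pi(g)f,w\rangle$. Hence $v$ is weakly smooth, and therefore smooth. Injectivity is clear from \eqref{equiv}.
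\end{proof}

\section{An estimate for distribution vectors}
\subsection{Quantisation of the partition of unity}
Let $\kappa(X)$, for $X\in\g$, be a smooth compactly supported function of the coefficients of the characteristic polynomial of $\ad X$. We choose it equal to one near $X=0$, and zero unless all eigenvalues of $\ad X$ lie in the unit disc. Then $\kappa$ is bounded and $H$-invariant, and its derivatives grow polynomially.

Let $S^j$ be the Fr\'echet space of smooth functions $a$ on $\g^*$ with
$$|\partial^\alpha a(\xi)|\le C_\alpha(1+|\xi|)^{j-|\alpha|/3}.$$
Write $a(\xi)=\int\hat a(X)e^{i\xi(X)}dX$. Integration by parts shows that $\hat a$ is the sum of a compactly supported distribution and a Schwartz function, both depending continuously on $a$. So for $v\in\HH^\infty$ the vector
$$\Op(a)v=\int_\g\hat a(X)\kappa(X)\pi(\exp X)v\,dX\in\HH$$
is well defined and continuous in $a\in S^j$. We have $\Op(1)=1$ and $\pi(h)\Op(a)\pi(h)^{-1}=\Op(a\circ h^{-1})$. For $\eta\in\Omega$ we put
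$$B(\eta)=\Op(\beta(\cdot,\eta)).$$

\begin{lemma}\label{identity}
For $t>0$ and $v\in\HH^\infty$,
$$v=\int_H\pi(h)B(h^{-1}\eta_t)\pi(h)^{-1}v\,dh,$$
and the integral converges absolutely in $\HH$.
\end{lemma}

\begin{proof}
The integrand is $\Op(a_h)v$, where $a_h(\xi)=\beta(h^{-1}u)$ and $u=(\xi,\eta_t)$. Here the constants may depend on $t$ and $R$. On the support of $a_h$ we have $|dE_u(hL)|\le1$. By convexity and \eqref{dist}, $E_u(o)\ge E_u(hL)-\log\|h\|$. With \eqref{proper} this gives $|u|\ge t\|h\|^3$, and so
$$\|h\|\le C(1+|\xi|)^{1/3}.$$
Also $|h^{-1}u|\ge c(1+|\xi|)/\|h\|$. Since $\beta$ is homogeneous,
$$|\partial^\alpha a_h(\xi)|\le C\bigl(\|h\|/|h^{-1}u|\bigr)^{|\alpha|}\le C(1+|\xi|)^{-|\alpha|/3}.$$
Thus the functions $\|h\|^Na_h$ are bounded in $S^{N/3}$. For large $N$ the integral $\int a_h\,dh$ therefore converges absolutely in $S^{N/3}$. It equals $1$ by Proposition~\ref{beta}.
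\end{proof}

\begin{lemma}\label{elliptic}
The operators $B(\eta)$ preserve $\HH^\infty$. If $m\ge k+\dim U$, then for every $n\ge0$ there is a constant $C$, independent of $\pi$ and of $\eta\in\Omega$, such that
$$\|B(\eta)v\|_{k,\eta}\le C\bigl(\|\Delta(\eta)v\|_{-k,\eta}+\|v\|_{-n,\eta}\bigr),\qquad v\in\HH^\infty.$$
\end{lemma}

\begin{proof}
Multiply $\beta$ by a smooth function which vanishes near $0$ and equals one for $|u|\ge1$. We obtain a classical symbol $\beta_1$ of order zero on $U$. Since $|\eta|\ge1$, Fourier inversion in $y$ gives
$$B(\eta)=\int_{U^*}\hat\beta_1(Z)\kappa(X)\pi_\eta(\exp Z)\,dZ,\qquad Z=(X,y).$$
Write $\hat\beta_1\kappa=\psi+\phi$, where $\psi$ is supported close to $0$ and $\phi$ is a Schwartz function supported in $\operatorname{supp}\kappa\times W^*$. Neither depends on $\pi$ or $\eta$.

We regard $\psi$ as a compactly supported distribution on $\Gamma$. It has Sobolev regularity $-\dim U$. Its wave front set lies over the identity and is disjoint from $\mathscr N$. Thus right convolution by $\Delta$ is a differential operator of order $2m$ which is non-characteristic on this wave front set. A microlocal parametrix (cf \cite[\S18.1]{hor}) gives
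$$\psi=\psi_1*\Delta+\psi_2,$$
where $\psi_2\in C_c^\infty(\Gamma)$ and $\psi_1$ is compactly supported of Sobolev regularity $2m-\dim U$. In particular $\psi_1\in C_c^{2k}(\Gamma)$.

For $a,b\in\UU_k$, the norm of $\pi_\eta(a*\psi_1*b)$ is at most $\|a*\psi_1*b\|_{L^1}$. Hence $\|\pi_\eta(\psi_1)f\|_{k,\eta}\le C\|f\|_{-k,\eta}$. In the same way $\|\pi_\eta(\psi_2)v\|_{k,\eta}\le C\|v\|_{-n,\eta}$.

It remains to treat $Q_\phi=\int\phi(Z)\pi_\eta(\exp Z)\,dZ$. Let $\Psi(z)=z/(e^z-1)$ and $Y\in U^*$. Multiplying $\pi_\eta(\exp Z)$ by $\pi_\eta(Y)$ on the left or on the right amounts to differentiating it along the vector field $\Psi(\pm\ad Z)Y$. On the support of $\phi$ this field and all its derivatives grow polynomially. This follows from Cauchy's formula on the circle $|z|=2$ and Cramer's rule for $(z-\ad Z)^{-1}$.

Integrating by parts, we find for all $a,b\in\UU$ that $a(\eta)Q_\phi b(\eta)=Q_{\phi'}$, with a Schwartz function $\phi'$ independent of $\pi$ and $\eta$. Hence $Q_\phi$ takes values in $\HH^\infty$, and $\|Q_\phi v\|_{k,\eta}\le C\|v\|_{-n,\eta}$. As $\pi_\eta(\psi)$ also preserves $\HH^\infty$, the lemma follows.
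\end{proof}

\subsection{The estimate}
\begin{thm}\label{estimate}
Let $k\ge0$, and let $N\ge1$ be an integer with $\int_H\|h\|^{2k-N}dh<\infty$. One can choose $m$, $R$ and $C$ so that
\begin{equation}\label{est}
|\langle f,v\rangle|^2\le C\,\langle\Delta(\eta_t)v,v\rangle\int_H\frac{\|\pi(h)^{-1}f\|_{-k}^2}{(1+t\|h\|)^N}\,dh
\end{equation}
for every unitary representation $\pi$ of $G$ and all $f\in\HH^{-k}$, $v\in\HH^\infty$ and $t>0$. In particular, the $H$-invariant element $D=\Delta(\eta_0)\in\UU(\g)$ satisfies
\begin{equation}\label{est0}
|\langle f,v\rangle|^2\le C\,\langle\pi(D)v,v\rangle\int_H\|\pi(h)^{-1}f\|_{-k}^2\,dh.
\end{equation}
\end{thm}

\begin{proof}
Put $l=k+N$ and take $m\ge l+\dim U$. Then choose $n$ and $R$ according to Lemma~\ref{apriori}, with $l$ in place of $k$. For $\eta\in\Omega$, Lemmas~\ref{apriori} and~\ref{bij} give $\|\Delta(\eta)^{-1}v\|_{l,\eta}\le C\|v\|_{n,\eta}$ on $\HH^\infty$. Since $\Delta(\eta)^{-1}$ is symmetric, duality gives
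$$\|\Delta(\eta)^{-1}f\|_{-n,\eta}\le C\|f\|_{-l,\eta},\qquad f\in\HH^\infty.$$
Put $K(\eta)=B(\eta)\Delta(\eta)^{-1}$. By Lemma~\ref{elliptic}, $\|K(\eta)f\|_{l,\eta}\le C\|f\|_{-l,\eta}$. So by \eqref{gain},
\begin{equation}\label{K}
|\langle K(\eta)f,f\rangle|\le C|\eta|^{-N}\|f\|_{-k}^2
\end{equation}
uniformly for $\eta\in\Omega$. On the other hand, Lemma~\ref{identity} and \eqref{equiv} give
$$\Delta(\eta_t)^{-1}f=\int_H\pi(h)K(h^{-1}\eta_t)\pi(h)^{-1}f\,dh.$$
By \eqref{K} and \eqref{proper}, $\langle\Delta(\eta_t)^{-1}f,f\rangle$ is thus bounded by a constant, independent of $t$, times the integral in \eqref{est}. The Cauchy--Schwarz inequality
$$|\langle f,v\rangle|^2\le\langle\Delta(\eta_t)^{-1}f,f\rangle\,\langle\Delta(\eta_t)v,v\rangle$$
now proves \eqref{est} for smooth $f$.

For fixed $t>0$ both sides of \eqref{est} are continuous in $f\in\HH^{-k}$, by the choice of $N$. So \eqref{est} holds for all such $f$. We obtain \eqref{est0} by dropping the denominator and then letting $t\to0$.
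\end{proof}

\section{Branching under a reductive subgroup}
\subsection{The absolutely continuous part}
Given $k$, let $D$ be as in Theorem~\ref{estimate} and let $\widetilde D\ge1$ be the Friedrichs extension of $\pi(D)$. It commutes with $\pi(H)$, and $\widetilde D^{1/2}\HH^\infty$ is dense in $\HH$.

\begin{prop}\label{factor}
Let $\Lambda\subset\widehat H$ be a Borel set of finite Plancherel measure. Let $T_\sigma:\HH^k\to\HH_\sigma\otimes\mathbb C^s$, for $\sigma\in\Lambda$, be a measurable family of $H$-intertwining operators with bounded Hilbert--Schmidt norms. Define
$$T:\HH^k\to\mathscr K=\int_\Lambda^\oplus\HH_\sigma\otimes\mathbb C^s\,d\sigma,\qquad Tv=\{T_\sigma v\}.$$
Then there is a bounded $H$-intertwining operator $S:\HH\to\mathscr K$ such that $T=S\widetilde D^{1/2}$ on $\HH^\infty$.
\end{prop}

\begin{proof}
For $w=\{w_\sigma\}\in\mathscr K$, define $f\in\HH^{-k}$ by $\langle f,v\rangle=\langle w,Tv\rangle$. If $\{e_j\}$ is an orthonormal basis of $\HH^k$, then
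$$\|\pi(h)^{-1}f\|_{-k}^2=\sum_j\Bigl|\int_\Lambda\langle\sigma(h)T_\sigma e_j,w_\sigma\rangle\,d\sigma\Bigr|^2 .$$
The $j$th integrand is $\operatorname{tr}(\sigma(h)F_j(\sigma))$, where $F_j(\sigma)$ has trace norm at most $\|T_\sigma e_j\|\|w_\sigma\|$.

If a field $F$ has integrable trace norm and square integrable Hilbert--Schmidt norm, then the function $\int\operatorname{tr}(\sigma(h)F(\sigma))\,d\sigma$ has squared $L^2$-norm $\int\|F(\sigma)\|_{HS}^2\,d\sigma$. This is the Plancherel inversion theorem (cf \cite[Ch.~4]{fuhr}). Hence
$$\int_H\|\pi(h)^{-1}f\|_{-k}^2\,dh\le\int_\Lambda\|T_\sigma\|_{HS}^2\|w_\sigma\|^2\,d\sigma\le C\|w\|^2.$$
Now \eqref{est0} yields $\|Tv\|\le C\|\widetilde D^{1/2}v\|$. The map $\widetilde D^{1/2}v\mapsto Tv$ therefore extends to the required operator.
\end{proof}

\begin{thm}[The Multiplicity Theorem]\label{main}
Let $H$ be a reductive subgroup of a Lie group $G$, and let $\pi$ be a unitary representation of $G$.

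a) For Plancherel almost every $\sigma\in\widehat H$,
$$\mult_2(\pi,\sigma)\ge\mult_\infty(\pi,\sigma).$$

b) Equality holds almost everywhere if some inclusion $\HH^k\to\HH$ is a Hilbert--Schmidt operator. In particular, \eqref{rule} holds whenever $G$ is real reductive and $\pi$ is irreducible.
\end{thm}

\begin{proof}
a) Let $I_k(\sigma)$ be the Hilbert space of Hilbert--Schmidt intertwining operators $\HH^k\to\HH_\sigma$. It is the joint kernel of the maps $T\mapsto T\pi(h)-\sigma(h)T$, with $h$ in a countable dense subset of $H$. So these spaces form a measurable field.

A continuous intertwining operator $\HH^\infty\to\HH_\sigma$ is bounded on some $\HH^k$, and hence from $\HH^{k+j}$ to $\HH_\sigma^j$ for all $j$. For large $j$ the inclusion $\HH_\sigma^j\to\HH_\sigma$ is Hilbert--Schmidt, by Harish-Chandra's bound on the multiplicities of $L$-types (cf \cite{frahm}). Therefore
$$\mult_\infty(\pi,\sigma)=\sup_k\dim I_k(\sigma).$$

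Suppose that a) fails. Then there are $k$, $s$ and a set $\Lambda$ of finite positive measure on which $\mult_2(\pi,\sigma)<s\le\dim I_k(\sigma)$. We choose $s$ orthonormal measurable sections of $I_k$ over $\Lambda$, take them as the components of $T_\sigma$, and apply Proposition~\ref{factor}.

The closure of $T\HH^\infty$ is an invariant subspace of $\mathscr K$. Since $H$ is of type I, it has the form $\int^\oplus_\Lambda\HH_\sigma\otimes Z_\sigma\,d\sigma$ with $Z_\sigma\subset\mathbb C^s$. Testing on a countable dense subset of $\HH^k$, we see that $T_\sigma$ takes values in $\HH_\sigma\otimes Z_\sigma$ for almost every $\sigma$. Its components are linearly independent, so $Z_\sigma=\mathbb C^s$.

Thus $S$ has dense range, and its polar decomposition embeds $\mathscr K$ in $\HH$ as a unitary $H$-module. The image lies in $\HH_{ac}$. Hence $\mult_2(\pi,\sigma)\ge s$ almost everywhere on $\Lambda$, a contradiction.

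b) The opposite inequality is the one proved in \cite{frahm}; we recall the argument. By the Gelfand--Kostyuchenko theorem (cf \cite{bern}), the Hilbert--Schmidt map from $\HH^k$ to the direct integral $\HH_{ac}$ is given fibrewise by bounded operators. Almost all of them are intertwining and have dense range. Their components are $\mult_2(\pi,\sigma)$ linearly independent intertwining operators. For irreducible representations of real reductive groups the hypothesis holds by Harish-Chandra's bound.
\end{proof}

\begin{cor}\label{discrete}
Let $\pi$ be any unitary representation of $G$ and let $\sigma\in\widehat H$ be square integrable. Every continuous intertwining operator $T:\HH^\infty\to\HH_\sigma$ is a pointwise limit of bounded intertwining operators $\HH\to\HH_\sigma$. The multiplicity of $\sigma$ as a direct summand of $\pi|_H$ equals $\mult_\infty(\pi,\sigma)$. If this number is finite, every such $T$ is bounded on $\HH$.
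\end{cor}

\begin{proof}
The set $\Lambda=\{\sigma\}$ has positive measure, and $T$ lies in some $I_k(\sigma)$. So $T=S\widetilde D^{1/2}$ by Proposition~\ref{factor}. This is the pointwise limit of the bounded operators $S\widetilde D^{1/2}1_{[1,j]}(\widetilde D)$. The bounded intertwining operators thus form a dense subspace of the continuous ones, and the other statements follow.
\end{proof}

\subsection{The support of the decomposition}
The next theorem has no exceptional set. Let $\Xi$ be Harish-Chandra's spherical function on $H$. The matrix coefficients of smooth vectors in a tempered unitary representation are bounded by $\Xi(h)$ times Sobolev norms of the two vectors (\cite{chh}, \cite{sun}). Also $\Xi(h)^2(1+\log\|h\|)^{-d}$ is integrable for some $d$ (cf \cite[Ch.~5]{wal}).

\begin{thm}\label{weak}
Let $\pi$ be any unitary representation of $G$. If $\sigma\in\widehat H$ is tempered and $\mult_\infty(\pi,\sigma)\ne0$, then $\sigma$ is weakly contained in $\pi|_H$.
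\end{thm}

\begin{proof}
We use a spectral radius argument in the manner of \cite{chh}. Let $T\ne0$ be an intertwining operator and let $v\in\HH^\infty$. Define $f$ by $\langle f,\cdot\,\rangle=\langle Tv,T\,\cdot\,\rangle$. For large $k$ we have $\|\pi(h)^{-1}f\|_{-k}\le C\,\Xi(h)$. Since
$$1+\log\|h\|\le(1+|\log t|)\bigl(1+\log(1+t\|h\|)\bigr),$$
the integral in \eqref{est} is at most $C(1+|\log t|)^d$. So for $w\in\HH^\infty$ and $0<t\le1$,
$$|\langle Tv,Tw\rangle|^2\le C(1+|\log t|)^d\bigl(\|\pi(D)w\|\|w\|+t\|w\|_{2m}^2\bigr).$$

Let $\phi=\phi^*\in C_c(H)$ and $\lambda>\|\pi(\phi)\|$. Let $c\ge\lambda$ bound the norm of $\pi(\phi)$ on $\HH^{2m}$. We take $w=\pi(\phi)^jv$ and $t=(\lambda/c)^{2j}$. As $\pi(D)$ commutes with $\pi(\phi)$, we get
$$|\langle Tv,\sigma(\phi)^jTv\rangle|^2\le Cj^d\lambda^{2j}\qquad(j\ge1).$$
Hence the spectral measure of $\sigma(\phi)$ at $Tv$ is carried by $[-\lambda,\lambda]$. The vectors $Tv$ are dense, so $\|\sigma(\phi)\|\le\|\pi(\phi)\|$. This inequality for all such $\phi$ is equivalent to weak containment.
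\end{proof}

\subsection{Homogeneous spaces and dual pairs}
\begin{cor}
Let $Y=Hy_0\cong H/H_0$ be a closed orbit in a rational representation $E$. For Plancherel almost every $\sigma$, the multiplicity of $\sigma$ in $L^2(Y)$ is $\dim(\HH_\sigma^{-\infty})^{H_0}$. In particular, a square integrable representation of $H$ with a non-zero $H_0$-invariant distribution vector embeds in $L^2(Y)$.
\end{cor}

\begin{proof}
The group $H_0$ is reductive, so $Y$ has an invariant measure. The upper bound for the multiplicity is in \cite{bern}. For the lower bound, let $G=H\ltimes E^*$ act on $\HH=L^2(Y)$, where $E^*$ acts by multiplication with unitary characters. Multiplication by a polynomial is then continuous on $\HH^\infty$.

The function $\inf\{\|h\|\mid hy_0=y\}$ is semialgebraic and locally bounded on the closed set $Y$, so it grows polynomially in $|y|$. It follows that the measure of $\{|y|\le s\}$ grows polynomially in $s$. Hence, for an $H_0$-invariant $\lambda\in\HH_\sigma^{-k}$, the integral
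$$T_\lambda v=\int_{H/H_0}v(hy_0)\sigma(h)\lambda\,d(hH_0)$$
defines a continuous intertwining operator $\HH^\infty\to\HH_\sigma^{-k}$. It commutes with $\UU(\mathfrak h)$, so it maps continuously into $\HH_\sigma$. The map $\lambda\mapsto T_\lambda$ is injective, and Theorem~\ref{main}~a) applies.
\end{proof}

\begin{remark}
Let $H$ be a member of a reductive dual pair in a metaplectic group, and let $G$ be its semidirect product with the Heisenberg group. The smooth vectors of the oscillator representation of $G$ form the Schwartz space. By Corollary~\ref{discrete}, a square integrable representation of $H$ occurs in Howe's correspondence if and only if it is a direct summand of the oscillator representation, whatever the sizes of the two groups.
\end{remark}

\section{Realisation of the singular part in rank one}
In this section $G$ is connected and reductive, $\pi$ is irreducible, and $H$ is connected and semisimple of real rank one. Let $P=MAN$ be a minimal parabolic subgroup of $H$. Write $A=\{a_t=\exp tX\}$, with $\ad X$ positive on $\mathfrak n$, and put $\rho=\frac12\operatorname{tr}(\ad X|_{\mathfrak n})$. Let
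$$\g=\bar\uu\oplus\mathfrak z\oplus\uu$$
be the decomposition into the negative, zero and positive eigenspaces of $\ad X$.

\subsection{Exponents}
We recall the argument of Casselman and Osborne \cite{co}. Modulo $\uu\,\UU(\g)$, the centre of $\UU(\g)$ maps into the centre of $\UU(\mathfrak z)$, and $X$ is integral over the image. Since $\pi$ has an infinitesimal character, there is a polynomial $q_1\ne0$ with $\pi(q_1(X))\in\pi(\uu\,\UU(\g))$. Taking products of translates of $q_1$, we get polynomials $q_i\ne0$ with
\begin{equation}\label{CO}
\pi(q_i(X))\in\pi(\uu^i\,\UU(\g)).
\end{equation}

Let $\mathscr J$ be the space of continuous linear functionals on $\HH^\infty$ which vanish on $\uu^i\HH^\infty$ for some $i$. By \eqref{CO}, $\mathscr J=\bigoplus_\mu\mathscr J_\mu$, where $\ell\in\mathscr J_\mu$ means that $e^{\mu t}\ell\circ\pi(a_{-t})$ is a polynomial in $t$. We call $\mu$ an \emph{exponent} of $\pi$ if $\mathscr J_\mu\ne0$.

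For $v,w\in\HH^\infty$ put $F_{v,w}(t)=\langle\pi(a_{-t})v,w\rangle$. Let $c_0$ be the least eigenvalue of $\ad X$ on $\uu$, and fix $j$ with $jc_0>\rho$. If $v\in\uu^j\HH^\infty$, then $F_{v,w}(t)=O(e^{-jc_0t})$ as $t\to+\infty$. For arbitrary $v$, \eqref{CO} therefore gives $q_j(-d/dt)F_{v,w}=O(e^{-jc_0t})$. Solving this differential equation, we obtain $k$ and $\varepsilon>0$ such that
\begin{equation}\label{asym}
F_{v,w}(t)=F^0_{v,w}(t)+O\bigl(e^{-(\rho+\varepsilon)t}\|v\|_k\|w\|_k\bigr).
\end{equation}
Here $F^0_{v,w}$ is a finite combination of functions $t^ie^{-\mu t}$ with $\re\mu\le\rho$, and the coefficients are continuous in $(v,w)$. Put $\ell_w(v)=F^0_{v,w}(0)$. By uniqueness of the expansion, $F^0_{v,w}(t)=\ell_w(\pi(a_{-t})v)$, and $\ell_w$ vanishes on $\uu^j\HH^\infty$. Thus $\ell_w\in\bigoplus_{\re\mu\le\rho}\mathscr J_\mu$.

The following lemma is a version for smooth vectors of the known relation between Jacquet modules and asymptotics (cf \cite{hs}). The proof imitates Casselman's canonical lifting for $p$-adic groups.

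\begin{lemma}\label{lift}
Let $v\in\HH^\infty$. Suppose that $F_{v,w}(t)=O((1+t)e^{-\rho t})$ for all $w$ in a dense subspace of $\HH^\infty$. Then $\ell(v)=0$ whenever $\ell\in\mathscr J_\mu$ and $\re\mu<\rho$.
\end{lemma}

\begin{proof}
By \eqref{asym} and continuity, $F_{v,w}(t)=O(e^{-ct})$ for all $c<\rho$ and all $w\in\HH^\infty$.

The map $Y\mapsto\ell\circ\pi(\exp Y)$ is a polynomial on $\uu$. Choose $\phi_+\in C_c^\infty(\uu)$ and $\phi_-\in C_c^\infty(\bar\uu)$ with integral one and with vanishing moments of orders $1,\dots,n$, where $n$ is large. We let them act through the exponential map. Then $\ell\circ\pi(\phi_+)=\ell$. By Taylor's formula,
$$\pi(\phi_-)\pi(a_{-t})v=\pi(a_{-t})\bigl(v+O(e^{-nc_0t})\bigr),$$
where the error is measured in any Sobolev norm.

Let $\psi$ be a test function on the analytic subgroup with Lie algebra $\mathfrak z$. Since $\g=\uu\oplus\mathfrak z\oplus\bar\uu$, the convolution $\phi_+*\psi*\phi_-$ is a test function on $G$. So $\ell\circ\pi(\phi_+*\psi*\phi_-)=\langle\,\cdot\,,w\rangle$ for some $w\in\HH^\infty$. For this $w$,
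$$F_{v,w}(t)=\ell(\pi(a_{-t})\pi(\psi)v)+O(e^{-\rho t}).$$
The first term on the right is $e^{-\mu t}$ times a polynomial, so it vanishes identically. We put $t=0$ and let $\psi$ tend to the Dirac measure.
\end{proof}

\subsection{The discrete summands}
\begin{prop}\label{pure}
The singular part is a discrete sum, $\HH_s=\widehat\bigoplus_\sigma\HH_\sigma\otimes Z_\sigma$. Each $L$-type occurs in only finitely many of the $\sigma$ with $Z_\sigma\ne0$.
\end{prop}

\begin{proof}
Let $V_i$ be the closure of $\uu^i\HH^\infty$ in $\HH^\infty$. It is $P$-invariant, and $\mathfrak nV_i\subset V_{i+1}$. Since $H=LP$, the closed subspace $V^i=\bigcap_{l\in L}\pi(l)V_i$ is $H$-invariant.

Modulo $\mathfrak n\,\UU(\mathfrak h)$, the Casimir element $\omega$ of $H$ equals $\omega'=Q(X)+\omega_M$, where $Q$ is a polynomial and $\omega_M$ is the Casimir element of $M$. For $v\in V^i$ and any polynomial $p$ we therefore have $p(\omega)v\equiv p(\omega')v$ modulo $V_{i+1}$.

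Fix an $L$-type $\gamma$. A fixed non-zero polynomial in $\omega_M$ annihilates all vectors of type $\gamma$, and $q_{i+1}(X)$ annihilates $\HH^\infty/V_{i+1}$. As $X$ and $\omega_M$ commute, there is a $p\ne0$ such that $p(\omega')v\in V_{i+1}$ for all smooth $v$ of type $\gamma$. Applying this to the $L$-translates of $v$, we see that $p(\omega)$ maps the $\gamma$-isotypic part of $V^i$ into $V^{i+1}$. After $j$ steps we obtain a polynomial $p\ne0$ with $p(\omega)\HH^\infty_\gamma\subset V^j$.

If $v\in V^j$, then \eqref{asym} and the Cartan decomposition show that $\langle\pi(h)v,v\rangle$ is in $L^2(H)$. By Godement's theorem \cite[13.8.6]{dix}, a square integrable continuous positive definite function is a coefficient of the regular representation. Hence $v\in\HH_{ac}$.

Thus $p(\omega)$ annihilates a dense subspace of the $\gamma$-isotypic part of $\HH_s$. In real rank one, the subrepresentation theorem shows that only finitely many irreducible representations contain $\gamma$ and have a given Casimir eigenvalue. This proves both claims.
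\end{proof}

For $\delta\in\widehat M$ and $\mu\in\mathbb C$, put $\delta_\mu(ma_tn)=e^{\mu t}\delta(m)$. Let $I(\delta,\mu)$ be the representation of $H$ by right translation on the smooth functions with $\phi(ph)=\delta_\mu(p)\phi(h)$. If $\re\mu<\rho$, it has a unique irreducible submodule $J(\delta,\mu)$. By the Langlands classification, every non-tempered irreducible representation arises exactly once in this way (cf \cite[Ch.~5]{wal}).

\begin{thm}\label{rankone}
a) Let $\re\mu<\rho$. Let $\mathscr D(\delta,\mu)$ be the space of continuous $P$-intertwining maps $\HH^\infty\to\delta_\mu$ which vanish on $\uu^i\HH^\infty$ for some $i$. The multiplicity of $J(\delta,\mu)$ as a direct summand of $\pi|_H$ equals $\dim\mathscr D(\delta,\mu)$. In particular, $J(\delta,\mu)$ is unitarisable if this space is non-zero.

b) If $\pi$ has no exponent with real part $\rho$, then
$$\pi|_H\cong\int_{\widehat H}^\oplus\mult_\infty(\pi,\sigma)\cdot\sigma\,d\sigma\ \oplus\ \widehat{\bigoplus_{\delta,\ \re\mu<\rho}}\dim\mathscr D(\delta,\mu)\cdot J(\delta,\mu).$$
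In general the two sides differ by at most a discrete sum of tempered representations which are not square integrable.
\end{thm}

\begin{proof}
Let $V$ and $V_\sigma$ be the spaces of $L$-finite vectors in $\HH^\infty$ and $\HH_\sigma$. By Proposition~\ref{pure}, the projection of $V$ to $\HH_s$ is a dense $(\mathfrak h,L)$-submodule of the algebraic sum $\bigoplus V_\sigma\otimes Z_\sigma$. Hence it equals $\bigoplus V_\sigma\otimes Z^0_\sigma$, with $Z_\sigma^0$ dense in $Z_\sigma$.

Suppose that $v\in V$ has no non-tempered component. Since $\Xi(a_{-t})=O((1+t)e^{-\rho t})$, Lemma~\ref{lift} applies to every translate of $v$. It gives
\begin{equation}\label{kill}
\ell(\pi(h)v)=0\qquad(h\in H,\ \ell\in\mathscr J_\mu,\ \re\mu<\rho).
\end{equation}

a) Write $J=J(\delta,\mu)$, and put $Z_J=0$ if $J$ is not unitarisable. An element $\ell\in\mathscr D(\delta,\mu)$ defines a homomorphism $V\to I(\delta,\mu)$, sending $v$ to the function $\ell(\pi(h)v)$. By \eqref{kill} it factors through the sum of the $V_\sigma\otimes Z_\sigma^0$ with $\sigma$ non-tempered. The only irreducible submodule of $I(\delta,\mu)$ is $J$. So $\mathscr D(\delta,\mu)$ embeds in the algebraic dual of $Z_J^0$, and $\dim\mathscr D(\delta,\mu)\le\dim Z_J$ in $\{0,1,\dots,\infty\}$.

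Conversely, let $z\in Z_J^0$. Define a bounded intertwining operator $S_z:\HH\to\HH_J$ by $\langle S_zv,w'\rangle=\langle v,w'\otimes z\rangle$. Given $w'\in V_J$, choose $w\in V$ of the form $w=w_{ac}+w'\otimes z$ with $w_{ac}\in\HH_{ac}$. For $v\in\uu^j\HH^\infty$ we then have
$$\langle J(a_{-t})S_zv,w'\rangle=F_{v,w}(t)-\langle\pi(a_{-t})v_{ac},w_{ac}\rangle=O((1+t)e^{-\rho t}).$$
Let $\operatorname{ev}:\HH_J^\infty\to\delta_\mu$ be evaluation at the identity. It is continuous by the Casselman--Wallach theorem. Lemma~\ref{lift}, applied to the representation $J$ with $G=H$, shows that $\operatorname{ev}(S_zv)=0$. Thus $z\mapsto\operatorname{ev}\circ S_z$ maps $Z_J^0$ antilinearly into $\mathscr D(\delta,\mu)$. It is injective, since $\operatorname{ev}$ vanishes on no non-zero invariant subspace. This gives the opposite inequality.

b) By Theorem~\ref{main}, Proposition~\ref{pure} and a), it remains to exclude tempered summands of $\HH_s$ when there is no exponent with real part $\rho$. If there were such a summand, we could choose $v\in V$ whose singular part is non-zero and tempered. By \eqref{kill}, every $\ell_w$ would vanish on all translates of $v$. By \eqref{asym} and Godement's theorem we would then have $v\in\HH_{ac}$, a contradiction.
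\end{proof}

\begin{remark}
Consider the non-trivial scalar holomorphic representations $\pi_\nu$ of the covering group of $SO_0(2,n)$, so that $\nu\ge(n-2)/2$, and let $\mathfrak h=\mathfrak{so}(1,n)$. If $\ad X=1$ on $\uu$, then $\rho=(n-1)/2$. The space $\mathscr J$ consists of derivatives at a real boundary point of the Lie ball, and the exponents are $\nu,\nu+1,\dots$. Only the first can be smaller than $\rho$, and $\mathscr J_\nu$ is spanned by evaluation at that point. So there is exactly one non-tempered summand if $\nu<(n-1)/2$, and none otherwise. This is the discrete part found in \cite{sep}.
\end{remark}

\end{document}
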